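\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bfg}{\mathbf{g}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\dU}{\dot{U}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\bi}{{\ol{\imath}}}
\newcommand{\bj}{{\ol{\jmath}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
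\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Canonical Bases of Kac-Moody Groups and Generalized Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every word in the simple root subgroups of a symmetrizable Kac-Moody group defines a cluster algebra.
We show that the theta bases of all these algebras glue to a single topological basis of the ring of functions on the group.
It is dual to a basis of the modified enveloping algebra which has nonnegative structure constants for both product and coproduct, and which descends to every extremal weight representation.
The triangular bases, and in symmetric type the generic bases, glue in the same way.
We deduce that for every acyclic cluster algebra, tame or wild, each of these bases consists entirely of generalized minors.
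\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An acyclic skew-symmetrizable matrix amounts to a Kac-Moody group $\hG$ together with a Coxeter element $c$.
Its cluster algebra, with suitable coefficients, is the ring of functions on the double Bruhat cell $G^{c,c^{-1}}$ of the derived subgroup $G$ \cite{BFZ05,Wil13}.
This ring therefore has two supplies of distinguished elements.
Cluster theory provides the cluster monomials and three standard ways of completing them to a basis: the theta basis \cite{GHKK18}, the triangular basis \cite{BZ14,Qin17}, and the generic basis \cite{Dup12}, which consists of the cluster characters of generic quiver representations.
The representation theory of $\hG$ provides the principal generalized minors, that is, the diagonal matrix coefficients of extremal weight vectors.
Both supplies are labelled by weights.

Yang and Zelevinsky \cite{YZ08} found that in finite type all cluster variables are minors.
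Rupel, Stella and Williams \cite{RSW16} extended this to the preprojective and postinjective variables of any type and to the regular variables of several affine types, and conjectured it in general.
They also exhibited minors equal to cluster characters of non-rigid representations, and asked which elements of canonical bases are minors.
In \cite{RSW19} they treated all cluster monomials of affine type, and showed by explicit computation that in type $A_1^{(1)}$ all three bases consist of minors.
The comparison of bases with minors in the other affine types is described as an ongoing project in \cite{RRS25}.
Our first result answers the question for these bases in every type.

\begin{theorem}\label{thm:intro minors}
Let $\hG$ be a symmetrizable Kac-Moody group.
Let $\cB$ stand for the theta basis, the triangular basis, or, if $\hG$ is of symmetric type, the generic basis.
For every weight $\lambda$ there is a principal generalized minor $\Delta^{\cB}_\lambda$ of weight $\lambda$ whose restriction to $G^{c,c^{-1}}$, for every Coxeter element $c$, is the element of $\cB$ with $\bfg$-vector $\lambda$.
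\end{theorem}

A single function serves for all orientations of the Dynkin diagram.
The reason is that the bases are restricted from the group itself.
To any word $\bk=(\kappa_1,\dots,\kappa_N)$ in the positive and negative simple roots, reduced or not, is attached the map
\[
(t_1,\dots,t_N,h)\mapsto x_{\kappa_1}(t_1)\cdots x_{\kappa_N}(t_N)h\in\hG .
\]
Its parameters form a seed $\Sigma_\bk$ \cite{BFZ05,FG06,SW21}, whose upper cluster algebra has a basis $\cB(\Sigma_\bk)$ of each of the three kinds.
Let $\cB(\hG)$ be the set of nonzero regular functions on $\hG$ whose pullback along \emph{every} word $\bk$ is either zero or an element of $\cB(\Sigma_\bk)$.
Our main result is that these infinitely many conditions have as many solutions as possible.

\begin{theorem}\label{thm:main}
Let $\hG$ and $\cB$ be as in Theorem~\ref{thm:intro minors}.
\begin{enumerate}
\item Every element of $\cB(\Sigma_\bk)$ which is polynomial in $t_1,\dots,t_N$ is the pullback of a unique element of $\cB(\hG)$.
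Every regular function on $\hG$ is uniquely a locally finite linear combination of elements of $\cB(\hG)$.
\item The set $\cB(\hG)$ is dual to a $\ZZ$-basis $\dot\cB$ of the integral form $\dU_\ZZ$ of the modified enveloping algebra.
\item The set $\cB(\hG)$ is perfect for the left and right actions of all Chevalley generators.
For every weight $\lambda$, the nonzero images of the elements of $\dot\cB$ form a basis of the universal extremal weight representation $V(\lambda)$.
\item For the theta basis, the structure constants of both $\cB(\hG)$ and $\dot\cB$ are nonnegative integers.
\end{enumerate}
\end{theorem}

The minor $\Delta_\lambda^\cB$ is the element dual to the idempotent $1_\lambda$.

The model for Theorem~\ref{thm:main} is the canonical basis of the modified quantum group \cite{Lus93,Kas94}.
The analogue of (4) for that basis was conjectured by Lusztig in symmetric type and proved by Fang and He \cite{FH26a,FH26b}; part (4) needs no symmetry hypothesis.
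On unipotent cells, the generic and triangular bases are known to come from the dual semicanonical and dual canonical bases \cite{GLS12,Qin20}.
Thus the generic case of (2) may be viewed as a semicanonical basis of the whole modified enveloping algebra.
For a finite-dimensional group, which is itself a cluster variety, triangular bases are constructed in \cite{Qin24b,QY25}, and representation-theoretic uses of theta bases go back to \cite{GHKK18}.
For cluster algebras of finite rank, Fei \cite{Fei23} proves under suitable hypotheses that the generic basis is biperfect, and conjectures the same for the other two.
Part (3) establishes this property for all three on the whole Kac-Moody group.

The proof computes no basis element and uses no classification of representations.
It rests on a comparison of neighboring words.
Exchanging two letters of opposite signs is at most a mutation.
Deleting a letter at either end freezes a vertex.
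Doubling a letter unfreezes a vertex which detects poles in the corresponding parameter.
It follows that basis elements on long words restrict to basis elements on short ones.
To go in the other direction, we observe that the divisibility conditions defining the upper cluster algebra express regularity along the boundary divisors of a Bott-Samelson variety.
The Borel-Weil theorem then provides enough functions on $\hG$ to force the extensions to exist.
Freezing is used systematically in \cite{Qin24b}, and our use of unfreezing was suggested by the extension theorem for theta functions of \cite{CMMM25}.

As in \cite{RSW19}, a minor depends on an extremal vector and a projection onto its span.
We ask only that this vector be extremal and that the representation be integrable.
We do not prove that the representations in Theorem~\ref{thm:intro minors} can be taken irreducible with finite-dimensional weight spaces, as they can in type $A_1^{(1)}$.

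\section{Background on minors, seeds, and canonical bases}

This section fixes notation and isolates the four properties of canonical bases that we use.
The ground field $\kk$ is algebraically closed of characteristic zero, and $[a]_+=\max(a,0)$.

\subsection{Kac-Moody groups and generalized minors}

Let $A=(a_{ij})_{i,j\in I}$, $I=\{1,\dots,n\}$, be a symmetrizable Cartan matrix.
Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ be its Kac-Moody algebra and $\hG$ the minimal Kac-Moody group \cite{KP83,Kum02}, with Cartan subgroup $\hH$, weight lattice $\hP$ and coroot subgroups $\varphi_i:SL_2\to\hG$.
The simple roots $\alpha_i\in\hP$ are linearly independent and $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$.
We fix fundamental weights $\omega_i\in\hP$ and put $\rho=\sum\omega_i$.

A \newword{letter} is an element of $I\sqcup\ol I$.
The letters $i$ and $\bi$ have \newword{color} $i$ and \newword{signs} $+1$ and $-1$, and the bar exchanges them.
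We write $e_i$, $e_\bi$ for the Chevalley generators, and put $\alpha_\bi=-\alpha_i$, $\alpha^\vee_\bi=-\alpha_i^\vee$, $e_\kappa^{(d)}=e_\kappa^d/d!$, $x_\kappa(t)=\exp(te_\kappa)$ and $\ol{s_i}=\varphi_i\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

The \newword{modified enveloping algebra} is $\dU=\bigoplus_{\lambda\in\hP}\dU1_\lambda$, where $\dU1_\lambda$ is the $\mathfrak g$-module freely generated by a vector $1_\lambda$ of weight $\lambda$, and the $1_\lambda$ are orthogonal idempotents \cite[Chapter 23]{Lus93}.
It has the triangular decomposition
\begin{equation}\label{eq:triangular}
\dU=\bigoplus_{\mu\in\hP}U(\mathfrak n_-)\otimes 1_\mu\otimes U(\mathfrak n_+).
\end{equation}
The elements $e_\kappa^{(d)}1_\lambda$ generate a subring $\dU_\ZZ$.

A \newword{representation} is an integrable $\mathfrak g$-module with weights in $\hP$, whose weight spaces may be infinite-dimensional.
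Both $\hG$ and $\dU$ act on it.
We therefore regard a \newword{matrix coefficient} $\psi(g)=\xi(gv)$ also as the linear form $\psi(u)=\xi(uv)$ on $\dU$.

A nonzero weight vector $v$ is \newword{extremal} if, for each $i$, every vector $\ol{s_{i_1}}\cdots\ol{s_{i_r}}v$ is killed by $e_i$ or by $e_\bi$ \cite{Kas94}.
Suppose a vector $v\neq 0$ has weight $\lambda$, and $\kappa$ is a letter of color $i$ with $d=\langle\lambda,\alpha_\kappa^\vee\rangle\ge0$.
Then $v$ is killed by $e_i$ or $e_\bi$ if and only if $e_\kappa v=0$, and in that case
\begin{equation}\label{eq:sl2}
e_{\ol\kappa}^{(d)}v=\pm\ol{s_i}\,v\ne0,\qquad e_{\ol\kappa}^{(d+1)}v=0,\qquad e_\kappa^{(d)}e_{\ol\kappa}^{(d)}v=v .
\end{equation}

\begin{definition}
Let $v\in V$ be an extremal vector of weight $\lambda$, and let $\xi\in V^*$ vanish on the other weight spaces and satisfy $\xi(v)=1$.
The function $g\mapsto\xi(gv)$ is a principal generalized minor of weight $\lambda$.
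\end{definition}

Let $\mathfrak a_\lambda\subset\dU1_\lambda$ be the common annihilator of all extremal vectors of weight $\lambda$.
Then $V(\lambda)=\dU1_\lambda/\mathfrak a_\lambda$ is the universal representation generated by such a vector $v_\lambda$.
If $\lambda$ is dominant or antidominant, $V(\lambda)$ is the irreducible highest- or lowest-weight representation, and we write $\Delta_\lambda(g)=\xi_\lambda(gv_\lambda)$ for the unique minor of weight $\lambda$.

A \newword{word} is a finite sequence of letters $\bk=(\kappa_1,\dots,\kappa_N)$, possibly empty.
A \newword{factor} of $\bk$ is a consecutive subword, and $\bk$ is \newword{sorted} if all barred letters precede all unbarred ones.
For a function $f$ on $\hG$ put
\[
f_\bk(t,h)=f\big(x_{\kappa_1}(t_1)\cdots x_{\kappa_N}(t_N)h\big).
\]
We call $f$ \newword{regular}, and write $f\in\kk[\hG]$, if every $f_\bk$ is regular on $\kk^N\times\hH$; these are the weakly regular functions of \cite{KP83}.
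Matrix coefficients are regular.
A sum of functions is \newword{locally finite} if for each word only finitely many terms have nonzero pullback.
We say $f$ has left weight $\mu$ and right weight $\lambda$ if $f(h'gh)=h'^\mu f(g)h^\lambda$.

The group acts on $\kk[\hG]$ by right translation.
We write $(e_\kappa f)(g)$ and $(fe_\kappa)(g)$ for the derivatives at $t=0$ of $f(gx_\kappa(t))$ and $f(x_\kappa(t)g)$.
On linear forms $\phi\in\dU^*$ the corresponding operations are $(e_\kappa\phi)(u)=\phi(ue_\kappa)$ and $(\phi e_\kappa)(u)=\phi(e_\kappa u)$.

\subsection{Seeds and upper cluster algebras}

A \newword{seed} $\Sigma=(M,\eta,\nu)$ consists of a lattice $M$, linearly independent vectors $\eta_k\in M$ and linear forms $\nu_k:M\to\ZZ$, indexed by a finite set $J$, such that the \newword{exchange matrix} $B=(b_{kl})=(\nu_k(\eta_l))$ is skew-symmetrizable.
We write $X^m$ for the monomials of $\kk[M]$ and put $\hat y_k=X^{\eta_k}$.
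We order $M$ by letting $m\le p$ if $p-m\in\sum\NN\eta_k$.
In the usual description by an extended exchange matrix of full rank, the $\eta_k$ are the columns and $\nu_k(m)$ is the exponent of the $k$-th cluster variable in $X^m$.

Let $\cU(\Sigma)$ be the algebra of those $F\in\kk[M]$ which satisfy, for all $k\in J$, the condition
\begin{itemize}
\item[$(D_k)$] for each $d>0$, the sum of the terms of $F$ with $\nu_k=-d$ is divisible by $(1+\hat y_k)^d$.
\end{itemize}
This is the upper bound of \cite{BFZ05}, which is shown there to be the upper cluster algebra.
The \newword{mutation} $\mu_k\Sigma=(M,\eta',\nu')$ is given by
\[
\eta_k'=-\eta_k,\quad \nu'_k=-\nu_k,\qquad \eta'_l=\eta_l+[b_{kl}]_+\eta_k,\quad \nu_l'=\nu_l+[-b_{lk}]_+\nu_k\quad(l\ne k).
\]
The substitution $\mu_k^*:X^m\mapsto X^m(1+\hat y_k)^{-\nu_k(m)}$ identifies $\cU(\mu_k\Sigma)$ with $\cU(\Sigma)$.
To \newword{freeze} an index is to remove it from $J$ without changing $M$.

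All these constructions respect the decomposition of $M$ into cosets of $\sum\ZZ\eta_k$.
The map $X^m\hat y^a\mapsto x^{\nu(m)}\hat y^a$, $a\in\ZZ^J$, identifies the span of the coset of $m$ with the Laurent polynomials of degree $\nu(m)=(\nu_k(m))_{k\in J}$ for the seed with principal coefficients.
Results about principal coefficients therefore apply to all seeds.

Let $\cO$ be the local ring of the affine line at $\tau=0$.
A \newword{$k$-arc} is a $\kk(\tau)$-point $\tau^{\nu_k}p$ of the torus $\operatorname{Spec}\kk[M]$, where $p\in\Hom(M,\cO^\times)$ and $1+\hat y_k(p)\in\tau\cO$.

\begin{lemma}\label{lem:arcs}
If $\eta_k$ is primitive, then $F$ satisfies $(D_k)$ if and only if its value on every $k$-arc lies in $\cO$.
\end{lemma}
\begin{proof}
Let $F_d$ be the part of $F$ with $\nu_k=d$.
The value on an arc is $\sum_d\tau^dF_d(p)$, so the condition is necessary.
Conversely, complete $\hat y_k$ to a system of monomial coordinates $(\hat y_k,w)$ and expand $F_d=\sum_{j\ge0}F_{d,j}(w)(1+\hat y_k)^j$.
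Take $p$ with $\hat y_k=-1+s\tau$ and with $s$, $w$ constant.
The value is $\sum\tau^{d+j}s^jF_{d,j}(w)$.
If it lies in $\cO$ for all $s$ and $w$, then $F_{d,j}=0$ whenever $d+j<0$.
\end{proof}

\subsection{Seeds from words}

Let $\bk=(\kappa_1,\dots,\kappa_N)$ be a word, and let $i_l$ and $\epsilon_l$ be the color and sign of $\kappa_l$.
Let $M_\bk$ be the lattice of tuples
\[
m=(m_1,\dots,m_N;\lambda_0,\dots,\lambda_N)\in\ZZ^N\times\hP^{N+1},\qquad \lambda_{l-1}=\lambda_l+m_l\alpha_{\kappa_l},
\]
and let $M_\bk^+$ be the subset where all $m_l\ge0$.
We identify $X^m$ with the function $t_1^{m_1}\cdots t_N^{m_N}h^{\lambda_N}$.
It is often convenient to move $h$ to the place just after the $r$-th factor.
This rescales the later parameters, and in the new parameters $X^m=t_1^{m_1}\cdots t_N^{m_N}h^{\lambda_r}$.
For $m\in M^+_\bk$ and $\phi\in\dU^*$ we put
\[
E^m=e_{\kappa_1}^{(m_1)}\cdots e_{\kappa_N}^{(m_N)}1_{\lambda_N},\qquad \phi_\bk=\sum_{m\in M_\bk^+}\phi(E^m)X^m .
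\]
In general $\phi_\bk$ is a formal sum.
For a matrix coefficient it is the pullback defined earlier.

Write $k^+$ and $k^-$ for the next and previous positions with the same color as $k$, and let $J$ be the set of $k$ for which $k^+$ exists.
For $k\in J$ of color $i$, let $\eta_k\in M_\bk$ have the entries
\[
m_k=-\epsilon_k,\qquad m_{k^+}=\epsilon_{k^+},\qquad \lambda_l=\alpha_i\quad(k\le l<k^+),
\]
all others being zero, and let
\begin{equation}\label{eq:nu}
\nu_k(m)=\frac12\Big\langle\epsilon_{k^+}\lambda_{k^+-1}-\epsilon_k\lambda_k-\sum_{k\le l\le k^+}m_l\alpha_{i_l}\,,\ \alpha_i^\vee\Big\rangle .
\end{equation}
This is an integer, since $\lambda_k-\lambda_{k^+-1}\equiv\sum_{k<l<k^+}m_l\alpha_{i_l}$ modulo $2\hP$.
The $\eta_k$ are primitive and linearly independent.
Evaluating $b_{kl}=\nu_k(\eta_l)$ gives $b_{k,k^+}=-b_{k^+,k}=\epsilon_{k^+}$ and, for $i_k\ne i_l$,
\begin{equation}\label{eq:B}
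b_{kl}=\frac{a_{i_ki_l}}2\cdot
\begin{cases}
\epsilon_l+\epsilon_{k^+}&k<l<k^+<l^+,\\
-\epsilon_k-\epsilon_{l^+}&l<k<l^+<k^+,\\
\epsilon_l-\epsilon_{l^+}&k<l<l^+<k^+,\\
\epsilon_{k^+}-\epsilon_k&l<k<k^+<l^+.
\end{cases}
\end{equation}
All other entries vanish.
We have thus defined a seed $\Sigma_\bk$.
Up to conventions on signs and transposition, its matrix $B_\bk$ is that of a double Bruhat cell \cite{BFZ05,Wil13} when $\bk$ is a double reduced word, and that of a double Bott-Samelson cell \cite{SW21} in general.

Let $\bk$ be sorted with $r$ barred letters.
We call $k\in J$ a \newword{middle} index if $k\le r<k^+$.
Equation~\eqref{eq:nu} becomes
\begin{equation}\label{eq:nu sorted}
\nu_k(m)=-m_k-m_{k^+}-\sum_{k<l<k^+}a_{i\,i_l}m_l+
\begin{cases}\langle\lambda_r,\alpha_i^\vee\rangle&\text{if $k$ is a middle index,}\\0&\text{otherwise.}\end{cases}
\end{equation}
With $h$ placed after the $r$-th factor, $\hat y_k=t_kt_{k^+}h^{\alpha_i}$ in the first case and $\hat y_k=(t_{k^+}/t_k)^{\epsilon_k}$ in the second.

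\subsection{Theta, triangular, and generic bases}\label{sec:bases}

Let $\cC$ be the class of matrices which, up to relabeling, are mutation equivalent to some $B_\bk$.
They carry the skew-symmetrizers inherited from $A$.
Changing all signs in a word shows that $\cC$ is closed under $B\mapsto-B$.
Every matrix in $\cC$ has a reddening sequence, that is, it is injective-reachable: this is proved for the $B_\bk$ in \cite[Section 4]{SW21}, and the property is mutation invariant \cite{Qin17}.

\begin{definition}\label{def:system}
Suppose given, for each $B\in\cC$ and $\bfg\in\ZZ^J$, a polynomial $F^B_\bfg\in\ZZ[y_k:k\in J]$ with constant term $1$.
For a seed $\Sigma$ with matrix $B$ put
\[
L_m=X^mF^B_{\nu(m)}(\hat y),\qquad\cB(\Sigma)=\{L_m:m\in M\}.
\]
We call $\cB$ a \newword{coherent system of bases} if the following hold.
\begin{itemize}
\item[(B1)] $\cB(\Sigma)$ is a basis of $\cU(\Sigma)$.
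\item[(B2)] $\mu_k^*\,\cB(\mu_k\Sigma)=\cB(\Sigma)$.
\item[(B3)] If deleting the index $k$ turns $(B,\bfg)$ into $(B',\bfg')$ with $B'\in\cC$, then $F^{B'}_{\bfg'}=F^B_\bfg|_{y_k=0}$.
\item[(B4)] $\cB(M,-\eta,\nu)=\cB(M,\eta,\nu)$.
\end{itemize}
\end{definition}

A basis element \newword{occurs} in $F$ if its coefficient is nonzero.
If $p$ is minimal among the labels of the elements occurring in $F$, then $X^p$ is a monomial of $F$.
Hence
\begin{equation}\label{eq:pointed}
\text{if $L_p$ occurs in $F$, then $p\ge m$ for some monomial $X^m$ of $F$.}
\end{equation}

\begin{proposition}\label{prop:three}
The theta bases, the common triangular bases specialized at $q=1$ and, for symmetric $A$, the generic bases are coherent systems.
\end{proposition}
\begin{proof}
\noindent{\bf Theta bases.}
We may assume that the $\nu_k$ are part of a basis of the dual lattice.
The scattering diagram of $\Sigma$ is the unique consistent diagram in $M_{\mathbb R}$ whose incoming walls are $(\nu_k^\perp,1+\hat y_k)$.
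For a general point $Q$, the sum over broken lines with initial exponent $m$ and endpoint $Q$ is denoted $\vartheta_{m,Q}$.
We take $L_m=\vartheta_{m,Q}$ with $Q$ in the chamber $C^+$ where all $\nu_k$ are positive.
In the presence of a reddening sequence these are Laurent polynomials satisfying (B1); see \cite[Proposition 0.14]{GHKK18} and \cite[Appendix A]{Qin24a}.
Property (B2) is the mutation invariance of scattering diagrams and broken lines \cite[Theorem 1.24, Proposition 3.6]{GHKK18}.
By uniqueness, the walls whose functions do not involve $\hat y_k$ form the diagram of the seed with $k$ frozen.
A broken line contributes to $F^B_\bfg|_{y_k=0}$ exactly when it bends only on these walls, which gives (B3).

For (B4), note that $(M,\eta,\nu)$ and $(M,\eta,-\nu)$ have the same diagram and opposite positive chambers.
Thus $\cB(M,\eta,-\nu)=\{\vartheta_{m,Q}\}_{m\in M}$ for $Q\in-C^+$.
A reddening sequence leads from $\Sigma$ to the seed attached to the chamber $-C^+$, which is $(M,-\eta,-\nu)$ up to relabeling.
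By mutation invariance the same set is therefore $\cB(M,-\eta,-\nu)$.
Now apply the automorphism $-1$ of $M$ to both seeds.

\noindent{\bf Triangular bases.}
The quantum upper cluster algebras of double Bott-Samelson cells have common triangular bases \cite[Theorem 1.1, Section 6]{Qin24b}.
These transfer, with the same polynomials $F^B_\bfg$, to other choices of coefficients \cite[Section 4]{Qin24b}.
A common triangular basis is compatibly pointed in all seeds.
This gives (B2), and also (B1) at $q=1$, since a compatibly pointed family of an injective-reachable seed is a basis \cite{Qin24a}.
Setting $y_k=0$ carries it to the common triangular basis of the frozen seed \cite[Section 3]{Qin24b}, which is (B3).
The anti-isomorphism fixing all Laurent monomials carries it to that of the opposite seed \cite[Section 2]{QY25}, which is (B4).
For an acyclic seed it is the basis of \cite{BZ14}, by \cite{Qin16}.

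\noindent{\bf Generic bases.}
We must specify potentials, which we take over $\mathbb C$.
By Lemma~\ref{lem:swap}(1) below, and because \eqref{eq:B} does not involve $\epsilon_1$, every $B_\bk$ is mutation equivalent to the matrix of an unbarred word.
Insert between its letters a new color $0$ with $a_{0i}=a_{i0}=-2$.
The word becomes reduced, and its matrix contains the old one as a principal submatrix; compare \cite{Qin24b}.
The quiver of a reduced word has a rigid potential with finite-dimensional Jacobian algebra \cite[Section 6]{BIRS11}.
These properties persist under restriction to full subquivers and under mutation \cite[Sections 6 and 8]{DWZ08}.
Hence every quiver in $\cC$ has such a potential.

The Jacobian algebra does not depend on its choice.
Indeed, work modulo paths of length at least $d$.
Rigidity says that the orbit of the potential under automorphisms of the path algebra has full tangent space, so this orbit is open.
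Any two rigid potentials are thus equivalent modulo paths of length at least $d$, and for large $d$ this identifies their Jacobian algebras.

Now $F^B_\bfg=\sum_a\chi(\mathrm{Gr}_aK)y^a$, where $K$ is the kernel of a generic map of injective modules $\bigoplus I_k^{[-g_k]_+}\to\bigoplus I_k^{[g_k]_+}$.
Property (B2) is due to \cite{Pla13}, and (B1) to \cite{Qin24a}.
Consider the left exact functor taking a module to its largest submodule vanishing at $k$.
It kills $I_k$, sends the other $I_l$ to the injectives of the restricted Jacobian algebra, and is surjective on morphisms between injectives.
This gives (B3).
Finally, generic kernels are the general points of the strongly reduced components of decorated representations \cite{Pla13}.
Vector space duality preserves such components, since it preserves the $E$-invariant \cite[Section 7]{DWZ10}.
It replaces $\bfg$ by $\bfg+B\,\underline\dim K$ and exchanges submodules with quotients.
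Thus $L_m$ is the basis element of $(M,-\eta,\nu)$ with label $m+\sum_k(\dim K_k)\eta_k$, which gives (B4).
\end{proof}

From now on $\cB$ is an arbitrary coherent system.
Properties (B3) and (B4) enter only through the next lemma.

\begin{lemma}\label{lem:extreme}
Let $\deg:M\to\ZZ$ be linear and vanish on every $\eta_l$ except possibly $\eta_k$.
Let $\Sigma_0$ be $\Sigma$ with $k$ frozen if $\deg\eta_k\ne0$, and $\Sigma$ itself otherwise.
Assume both matrices lie in $\cC$.
Then taking the part of lowest degree is a bijection $\cB(\Sigma)\to\cB(\Sigma_0)$, and so is taking the part of highest degree.
If all monomials of $F\in\cU(\Sigma)$ have their degrees in some interval, so do those of every basis element occurring in $F$.
\end{lemma}
\begin{proof}
If $\deg\eta_k\ge0$, the lowest part of $L_m$ is the element of $\cB(\Sigma_0)$ with label $m$, by (B3).
If $\deg\eta_k<0$, first apply (B4) to $\Sigma$ and $\Sigma_0$.
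For highest parts replace $\deg$ by $-\deg$.
Since $\cB(\Sigma_0)$ is linearly independent, neither lowest nor highest parts can cancel in a linear combination.
\end{proof}

\section{Canonical bases as functions on the group}

In this section we prove Theorem~\ref{thm:main}.
Section~\ref{sec:moves} compares the bases of neighboring words, and Section~\ref{sec:BS} relates their upper cluster algebras to functions on $\hG$.
The gluing is carried out in Section~\ref{sec:gluing}, and the remaining subsections draw the consequences.

\subsection{Exchanging, doubling, and deleting letters}\label{sec:moves}

Let $\cR_\bk\subset\cU(\Sigma_\bk)$ and $\cB_\bk\subset\cB(\Sigma_\bk)$ consist of the elements which are polynomial in $t_1,\dots,t_N$.

\begin{lemma}\label{lem:swap}
Let $\bk$ have the letters $(\bi,j)$ in positions $k,k+1$, and let $\bk'$ have $(j,\bi)$ there instead.
Identify $M_{\bk'}$ with $M_\bk$ by exchanging $m_k$ and $m_{k+1}$ and keeping $\lambda_l$ for $l\ne k$.
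\begin{enumerate}
\item If $i\ne j$ then $\Sigma_{\bk'}=\Sigma_\bk$ up to relabeling. If $i=j$ then $\Sigma_{\bk'}=\mu_k\Sigma_\bk$.
\item Let $S$ be the identity in the first case and $\mu_k^*$ in the second. Then $f_\bk=Sf_{\bk'}$ for every $f$ in $\kk[\hG]$ or in $\dU^*$. Moreover $S\cR_{\bk'}=\cR_\bk$ and $S\cB_{\bk'}=\cB_\bk$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p$ and $q$ be the exponents of the letters $\bi$ and $j$.
Thus $\lambda_k=\lambda_{k+1}+q\alpha_j=\lambda_{k-1}+p\alpha_i$ in $\bk$, and $\lambda_k=\lambda_{k+1}-p\alpha_i=\lambda_{k-1}-q\alpha_j$ in $\bk'$.

Suppose $i\ne j$.
The $\eta_l$ visibly agree.
A form \eqref{eq:nu} can change only if its interval begins or ends at one of the two letters.
For the interval beginning at $\bi$, the terms $\lambda_k-q\alpha_j$ for $\bk$ are replaced by $\lambda_{k+1}$ for $\bk'$, and these are equal.
The other three cases follow in the same way from the other three expressions for $\lambda_k$.
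Part (2) holds because $e_\bi$ and $e_j$ commute.

Suppose $i=j$.
Then $\eta'_k=-\eta_k$ and
\[
\nu_k=-\nu_k'=\langle\lambda_{k+1},\alpha_i^\vee\rangle+q-p=\langle\lambda_{k-1},\alpha_i^\vee\rangle+p-q .
\]
By \eqref{eq:B}, the positive entries in row $k$ of $B_\bk$ are $b_{kl}=-b_{lk}=1$ for $l\in\{k^-,k+1\}\cap J$.
For these $l$ we have $\eta'_l=\eta_l+\eta_k$ by inspection.
The two expressions for $\nu_k$ show that also $\nu'_l=\nu_l+\nu_k$.
The remaining $\eta_l$ and $\nu_l$ are unchanged, which proves (1).

With $D=1+ts$ we have
\[
x_\bi(t)x_i(s)=x_i(s/D)\,x_\bi(tD)\,D^{-\alpha_i^\vee},
\]
both in $\hG$ and as a formal identity in $U(\mathfrak g)[[t,s]]$.
This substitution multiplies $X^m$ by $D^{-\nu_k(m)}$, and $D=1+\hat y_k$.
So $f_\bk=\mu_k^*f_{\bk'}$, where on formal sums $\mu_k^*$ acts by expansion in powers of $\hat y_k$.
As $\eta_k\in M^+_\bk$, this action is a bijection of the formal sums over $M_\bk^+$.
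The last assertions now follow from (B2).
\end{proof}

Every word can be sorted by such exchanges.
For theta functions the next lemma is a case of the valuative independence theorem of \cite{CMMM25}.

\begin{lemma}\label{lem:double}
The set $\cB_\bk$ is a basis of $\cR_\bk$.
\end{lemma}
\begin{proof}
Fix $F\in\cR_\bk$ and a position $r$.
We must show that the basis elements occurring in $F$ are polynomial in $t_r$.
Define a seed $\widetilde\Sigma$ on $M_\bk\oplus\ZZ$, with index set $J\sqcup\{*\}$, by
\[
\tilde\eta_l=(\eta_l,0),\quad\tilde\eta_*=(0,1),\qquad\tilde\nu_l(m,d)=\nu_l(m)-d\,(\eta_l)_r,\quad\tilde\nu_*(m,d)=m_r .
\]
Here $(\eta_l)_r$ is the entry $m_r$ of $\eta_l$.
The matrix of $\widetilde\Sigma$ extends $B_\bk$ by $b_{*,r^-}=b_{r,*}=\epsilon_r$ and $b_{r^-,*}=b_{*,r}=-\epsilon_r$; entries involving nonexistent indices are omitted.

This matrix lies in $\cC$.
To see it, repeat the $r$-th letter of $\bk$, and label the two copies $*$ and $r$.
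By \eqref{eq:B} the matrix of the new word has $b_{r^-,*}=b_{*,r}=\epsilon_r$ and $b_{r^-,r}=0$.
No other index is adjacent to $*$, and all remaining entries are those of $B_\bk$.
Its mutation at $*$ is the matrix of $\widetilde\Sigma$.

Now $F\in\cU(\widetilde\Sigma)$, because $(D_*)$ is vacuous for a polynomial in $t_r$.
Apply Lemma~\ref{lem:extreme} with $\deg(m,d)=d$.
Each $L\in\cB(\widetilde\Sigma)$ occurring in $F$ is homogeneous of degree zero.
It equals its lowest part, so it lies in $\cB(\Sigma_\bk)$.
It also satisfies $(D_*)$, and no nonzero homogeneous element is divisible by $1+\hat y_*$.
Hence $L$ has no terms with $m_r<0$.
\end{proof}

Finally we append a letter $\kappa$ to $\bk$.
Then $M_{\bk\kappa}=M_\bk\oplus\ZZ$, so $\kk[M_{\bk\kappa}]=\kk[M_\bk][s^{\pm1}]$, and similarly for $\kappa\bk$.
For $f$ in $\kk[\hG]$ or $\dU^*$ we have
\begin{equation}\label{eq:append}
f_{\bk\kappa}=\sum_{d\ge0}(e_\kappa^{(d)}f)_\bk\,s^d,\qquad f_{\kappa\bk}=\sum_{d\ge0}(fe_\kappa^{(d)})_\bk\,s^d .
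\end{equation}
If $\bk$ is given as a factor of $\bl$, \newword{restriction} from $\bl$ to $\bk$ means setting the other parameters to zero.
It sends $f_\bl$ to $f_\bk$.

\begin{lemma}\label{lem:ends}
\mbox{}
\begin{enumerate}
\item Restriction to a factor maps $\cB_\bl$ to $\cB_\bk\cup\{0\}$, and is injective on the elements not sent to zero.
\item Let $\bl=\bk\kappa$ or $\kappa\bk$. The leading coefficient in $s$ of an element of $\cB_\bl$ lies in $\cB_\bk$, and together with the degree in $s$ it determines that element. The degree in $s$ of $F\in\cR_\bl$ is the largest degree of a basis element occurring in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) it also suffices to treat $\bl=\bk\kappa$ or $\kappa\bk$.
The seed $\Sigma_\bl$ has at most one index more than $\Sigma_\bk$.
For the new index $\hat y$ has degree $\pm1$ in $s$.
For the old indices, $\eta_l$ and $\nu_l$ involve only the summand $M_\bk$.
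Lemma~\ref{lem:extreme} therefore applies to the degree in $s$, with $\cB(\Sigma_0)=\{Ls^d:L\in\cB(\Sigma_\bk),\,d\in\ZZ\}$, and gives both statements.
\end{proof}

\subsection{Upper cluster algebras via Bott-Samelson varieties}\label{sec:BS}

Put
\[
n_i(\tau)=\varphi_i\begin{pmatrix}\tau&-1\\1&0\end{pmatrix},\qquad b_i(\tau)=\varphi_i\begin{pmatrix}\tau^{-1}&1\\0&\tau\end{pmatrix}.
\]
Then $n_i(0)=\ol{s_i}$, and $b_i(\tau)$ lies in the positive Borel subgroup $B_+$.
Since $e_i$ commutes with $e_\bj$ for $j\neq i$, we have
\begin{equation}\label{eq:nb}
x_\bi(\tau^{-1})=n_i(\tau)b_i(\tau),\qquad b_i(\tau)\,x_\bj(\tau^{-a_{ij}}s)=x_\bj(s)\,b_i(\tau)\quad(j\ne i).
\end{equation}

\begin{proposition}\label{prop:pullback}
For every $f\in\kk[\hG]$ and every word $\bk$ we have $f_\bk\in\cR_\bk$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:swap} we may assume $\bk$ sorted, and we place $h$ between its two halves.
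Call a family $g(\tau)$ of elements of $\hG$ \emph{integral} if it is a product of elements of $\hH(\cO)$ and elements $x_\kappa(a)$ with $a\in\cO$.
Then $f(g(\tau))\in\cO$.
Elements of $\varphi_i(SL_2(\cO))$ are integral, since $SL_2(\cO)$ is generated by elementary matrices.
By Lemma~\ref{lem:arcs} it suffices to show that every $k$-arc gives an integral family.

Let $k$ have color $i$.
By \eqref{eq:nu sorted}, on a $k$-arc we have $t_k,t_{k^+}\in\tau^{-1}\cO^\times$ and $t_l\in\tau^{-a_{i\,i_l}}\cO^\times$ for $k<l<k^+$.
The other $t_l$ are units.
Apply \eqref{eq:nb} with the uniformizer $1/t$ in place of $\tau$.
It shows that $x_\bi(t)x_\bj(t')x_\bi(-t)$ is integral whenever $j\ne i$, $t\in\tau^{-1}\cO^\times$ and $t'\in\tau^{-a_{ij}}\cO$.
By the Chevalley involution the same holds without bars.

If $k$ is not a middle index, then $h\in\hH(\cO)$ and $t_k+t_{k^+}\in\cO$.
The part of the product from position $k$ to position $k^+$ has the form
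\[
x_{\kappa_k}(t_k)\,Y\,x_{\kappa_k}(t_{k^+})=\big[x_{\kappa_k}(t_k)\,Y\,x_{\kappa_k}(-t_k)\big]\,x_{\kappa_k}(t_k+t_{k^+}),
\]
which is integral.
If $k$ is a middle index, then $h=\tau^{\alpha_i^\vee}h_0$ with $h_0\in\hH(\cO)$.
The same part of the product is now
\[
x_\bi(t_k)Y_-hY_+x_i(t_{k^+})=\big[x_\bi(t_k)Y_-x_\bi(-t_k)\big]\big[x_\bi(t_k)hx_i(t_{k^+})\big]\big[x_i(-t_{k^+})Y_+x_i(t_{k^+})\big].
\]
The outer brackets are integral as before.
So is the inner one, which equals
\[
\varphi_i\begin{pmatrix}\tau&\tau t_{k^+}h_0^{\alpha_i}\\ \tau t_k&(1+\hat y_k)/\tau\end{pmatrix}h_0 .\qedhere
\]
\end{proof}

If all letters of $\bk$ have the same sign, the conditions $(D_k)$ do not involve $h$.
In that case we put $\cR^\circ_\bk=\cR_\bk\cap\kk[t_1,\dots,t_N]$ and $x_\bk(t)=x_{\kappa_1}(t_1)\cdots x_{\kappa_N}(t_N)$.

\begin{proposition}\label{prop:BS}
Let $F\in\cR^\circ_\bk$.
If $\bk$ is barred, then $F(t)=\xi(x_\bk(t)v_\Lambda)$ for some dominant $\Lambda$ and some $\xi$ in the restricted dual of $V(\Lambda)$.
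If $\bk$ is unbarred, then $F(t)=\xi_\Lambda(x_\bk(t)v)$ for some dominant $\Lambda$ and some $v\in V(\Lambda)$.
\end{proposition}
\begin{proof}
By \eqref{eq:nu sorted}, reversing the word and changing its signs preserves the conditions $(D_k)$.
So the second statement follows from the first by transposition, and we take $\bk$ barred.

Let $P_i\supset B_+$ be the minimal parabolic subgroups, and let
\[
Z=P_{i_1}\times^{B_+}\cdots\times^{B_+}P_{i_N}/B_+
\]
be the Bott-Samelson variety, which is smooth and projective.
We use the following form of the Borel-Weil theorem, due to Kumar and Mathieu and valid for arbitrary words \cite[Section 8.1]{Kum02}.
For dominant $\Lambda$, the maps $(p_1,\dots,p_N)\mapsto\xi(p_1\cdots p_Nv_\Lambda)$ exhaust the global sections of the corresponding line bundle $\cL_\Lambda$ on $Z$.

We have $P_i=x_\bi(\kk)B_+\sqcup\ol{s_i}B_+$.
Hence the points $[x_{\kappa_1}(t_1),\dots,x_{\kappa_N}(t_N)]$ form an open cell $C\cong\kk^N$ of $Z$, on which $F$ is regular.
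The prime divisors in $Z\setminus C$ are $Z_1,\dots,Z_N$, where $Z_k$ is the closure of the set of points
\[
[x_{\kappa_1}(t_1),\dots,x_{\kappa_{k-1}}(t_{k-1}),\ol{s_{i_k}},p_{k+1},\dots,p_N].
\]

Let $k\in J$ have color $i$.
We claim that $F$ has no pole along $Z_k$.
Define $\gamma:\kk^N\to Z$, in coordinates $\tau$ and $(w_l)_{l\ne k}$, by
\[
p_k=n_i(\tau),\qquad p_{k^+}=n_i(\tau)^{-1}x_\bi(w_{k^+}),\qquad p_l=x_{\kappa_l}(w_l)\quad(l\ne k,k^+).
\]
The coordinates can be recovered one after another from the image point, so $\gamma$ is injective.
By Zariski's main theorem it is an open embedding.
It maps $\{\tau=0\}$ onto an open subset of $Z_k$.
For $\tau\ne0$, Equation~\eqref{eq:nb} shows that its value is the point of $C$ with
\[
t_k=\tau^{-1},\qquad t_l=\tau^{-a_{i\,i_l}}w_l\quad(k<l<k^+),\qquad t_{k^+}=w_{k^+}-\tau^{-1},
\]
and $t_l=w_l$ otherwise.
For fixed nonzero $w_l$ this is a $k$-arc, so the claim follows from Lemma~\ref{lem:arcs}.

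The section $\sigma=\Delta_\rho(p_1\cdots p_N)$ of $\cL_\rho$ takes the value $1$ at the chosen representatives of the points of $C$.
Let $k\notin J$ have color $i$.
Then $p_{k+1},\dots,p_N$ preserve the line through $v_{\omega_i}$, so $\Delta_{\omega_i}(p_1\cdots p_N)$ vanishes on $Z_k$.
As $\Delta_\rho=\prod_j\Delta_{\omega_j}$, so does $\sigma$.
Therefore $F\sigma^d$ is a global section of $\cL_{d\rho}$ for large $d$, and the Borel-Weil theorem gives the result with $\Lambda=d\rho$.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $\bk$ be any word and $L\in\cB_\bk$.
\begin{enumerate}
\item There is a linear form $\phi\in\dU^*$ with $\phi_\bk=L$.
\item There is a matrix coefficient $\psi$, killed on either side by a power of every $e_\kappa$, such that $L$ occurs in $\psi_\bk$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:swap} we may assume that $\bk=\bk_-\bk_+$ is sorted, and we place $h$ between its halves.
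The conditions $(D_k)$ at the indices which are not middle show that
\[
\cR_\bk\subset\cR^\circ_{\bk_-}\otimes\kk[\hH]\otimes\cR^\circ_{\bk_+}.
\]
So $L$ is a sum of products $F_-h^\mu F_+$.
By Proposition~\ref{prop:BS} we may write $F_-=\xi(x_{\bk_-}(t)v_\Lambda)$ and $F_+=\xi_{\Lambda'}(x_{\bk_+}(t)v)$.
By \eqref{eq:triangular}, the formula $u_-1_{\mu'}u_+\mapsto\delta_{\mu\mu'}\,\xi(u_-v_\Lambda)\,\xi_{\Lambda'}(u_+v)$ defines a linear form on $\dU$, and its pullback is $F_-h^\mu F_+$.
This proves (1).

Choose dominant weights with $\Lambda_1-\Lambda_2=\mu-\Lambda-\Lambda'$, and consider the matrix coefficient
\[
\xi(gv_\Lambda)\,\xi_{\Lambda'}(gv)\,\Delta_{\Lambda_1}(g)\,\Delta_{-\Lambda_2}(g).
\]
It is killed on either side by powers of the $e_\kappa$.
Its pullback is $F_-h^\mu F_+$ plus terms involving $h^{\mu+\beta}$, where $\beta$ is a nonzero sum of simple roots.
Now write $L=L_m$, and let $\mu$ be the exponent of $h$ in $X^m$.
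The exponent of $h$ in each $\hat y_k$ is zero or a simple root.
Summing the functions just constructed over the terms of $L$ involving $h^\mu$, we obtain $\psi$ such that $\psi_\bk-L$ involves only such $h^{\mu+\beta}$.
By \eqref{eq:pointed}, $L$ does not occur in $\psi_\bk-L$.
Hence it occurs in $\psi_\bk$.
\end{proof}

\subsection{Gluing}\label{sec:gluing}

Recall that $\cB(\hG)$ is the set of nonzero $\Phi\in\kk[\hG]$ with $\Phi_\bk\in\cB_\bk\cup\{0\}$ for all words $\bk$.

\begin{theorem}\label{thm:gluing}
For every word $\bk$ and every $L\in\cB_\bk$ there is a unique $\Phi\in\cB(\hG)$ with $\Phi_\bk=L$.
It is a matrix coefficient, has a left and a right weight, and is killed on either side by a power of every $e_\kappa$.
Every $f\in\kk[\hG]$ is uniquely a locally finite sum $\sum c_\Phi\Phi$ over $\cB(\hG)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:pullback} and Lemma~\ref{lem:double}, each pullback $f_\bl$ of a regular function is a finite combination of elements of $\cB_\bl$.
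Lemma~\ref{lem:ends}(1) then implies the following for any factor $\bl'$ of $\bl$.
\begin{itemize}
\item[$(*)$] The elements occurring in $f_{\bl'}$ are exactly the nonzero restrictions of the elements occurring in $f_\bl$, and the coefficients agree.
\end{itemize}

Choose words $\bk=\bl_0,\bl_1,\bl_2,\dots$, each a factor of the next, such that every word is a factor of one of them.
Let $\psi$ be as in Proposition~\ref{prop:lift}(2).
By $(*)$, some element $L^{(a)}\in\cB_{\bl_a}$ occurring in $\psi_{\bl_a}$ restricts to $L$.
By Lemma~\ref{lem:ends}(1) no other element of $\cB_{\bl_a}$ restricts to $L$.
This proves the uniqueness of $\Phi$, and shows that $L^{(a+1)}$ restricts to $L^{(a)}$.

By Proposition~\ref{prop:lift}(1), $L^{(a)}$ is the pullback of a linear form $\phi^{(a)}$.
The forms $\phi^{(a)}$ and $\phi^{(a+1)}$ agree on the span of the $E^m$ with $m\in M^+_{\bl_a}$.
These spans increase and exhaust $\dU$.
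We thus obtain $\phi\in\dU^*$ with $\phi_{\bl_a}=L^{(a)}$ for all $a$.
By $(*)$ again, for every word $\bl$ the pullback $\phi_\bl$ is zero or an element of $\cB_\bl$ occurring in $\psi_\bl$.

Suppose $e_\kappa^d\psi=0$.
By Lemma~\ref{lem:ends}(2), $\phi_{\bl\kappa}$ has degree less than $d$ in $s$ for every $\bl$.
So $e_\kappa^d\phi=0$ by \eqref{eq:append}.
The same argument applies on the other side.
The first and last weights of each $\eta_k$ vanish, so all monomials of all the $L^{(a)}$ have the same first weight $\mu$ and the same last weight $\lambda$.
Thus $\phi$ is supported on $1_\mu\dU1_\lambda$.
The $\mathfrak g$-submodule of $\dU^*$ generated by the weight vector $\phi$ is therefore integrable.
Since $\phi(u)=(u\phi)(1_\mu)$, the form $\phi$ is a matrix coefficient of this representation.
The corresponding function on $\hG$ is the required $\Phi$.

Finally, given $f\in\kk[\hG]$ and $\Phi\in\cB(\hG)$, choose $\bk$ with $\Phi_\bk\ne0$ and let $c_\Phi$ be the coefficient of $\Phi_\bk$ in $f_\bk$.
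Any two words are factors of their concatenation, so by $(*)$ this does not depend on $\bk$.
The sum $\sum c_\Phi\Phi$ is locally finite and has the same pullbacks as $f$, and no other choice of coefficients does.
\end{proof}

\begin{example}
For $SL_2$ write $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$.
The word $(\ol1,1)$ shows that $\cB(SL_2)$ consists of the monomials in $a,b,c$ and the monomials in $b,c,d$.
The word $(1,\ol1,1)$ has a seed of type $A_2$, with $\hat y_1=(t_1t_2)^{-1}$ and $\hat y_2=t_2t_3$.
At $h=1$ the pullbacks are $c=t_2$ and
\[
a=t_1t_2(1+\hat y_1),\qquad b=t_1(1+\hat y_2+\hat y_1\hat y_2),\qquad d=1+\hat y_2 .
\]
Up to frozen monomials these are the three non-initial cluster variables.
Here $b$ is compatible with both $a$ and $d$, as the theorem requires.
\end{example}

\begin{remark}
If $\bk$ is a sorted double reduced word for $(u,v)$, its torus is open in the double Bruhat cell $\hG^{u,v}$ \cite{FZ99,Wil13}.
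The product of minors $\Delta_\rho(\ol u^{-1}g)\,\Delta_\rho(g\,\ol{v^{-1}})$ pulls back to a monomial $X^m$ with all $m_l>0$, and \eqref{eq:nu sorted} gives $\nu(m)=0$.
Multiplication by $X^m$ permutes $\cB(\Sigma_\bk)$, and a large power of it carries any given element into $\cB_\bk$.
So, up to frozen monomials, $\cB(\hG)$ restricts onto the basis of every double Bruhat cell in its factorization coordinates.
\end{remark}

\subsection{The dual basis and extremal weight representations}

\begin{theorem}\label{thm:dual}
There is a unique basis $\dot\cB=\{b_\Phi\}_{\Phi\in\cB(\hG)}$ of $\dU$ with $\Phi'(b_\Phi)=\delta_{\Phi\Phi'}$.
It is a $\ZZ$-basis of $\dU_\ZZ$ and contains all the elements $e_\kappa^{(d)}1_\lambda$.
\end{theorem}
\begin{proof}
Let $\bk$ be sorted and $m\in M_\bk^+$.
The number $\Phi(E^m)$ is the coefficient of $X^m$ in $\Phi_\bk$.
It vanishes unless $\Phi_\bk=L_p$ with $p\in M^+_\bk$ and $p\le m$, and it is $1$ if $p=m$.
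There are only finitely many such $p$: they have the same last weight as $m$, and $\sum p_l\le\sum m_l$ because each $\hat y_k$ has total degree $0$ or $2$ in the $t_l$.
The $E^m$ of sorted words span $\dU$.
Hence $u\mapsto(\Phi(u))_\Phi$ maps $\dU$ to the direct sum $\bigoplus_\Phi\kk$.
It maps $\dU_\ZZ$ to $\bigoplus_\Phi\ZZ$, since all pullbacks of $\Phi$ have integer coefficients.
Every $\Phi$ pulls back to some $L_m$ on some sorted word.
Induction on the finite set of $p\le m$ above shows that the corresponding unit vector is in the image of $\dU_\ZZ$.

It remains to see that the map is injective.
If all $\Phi$ vanish on $u$, then by Theorem~\ref{thm:gluing} so do all matrix coefficients.
Thus $u$ annihilates every representation.
But $\dU$ acts faithfully on the sum of the representations $V(\Lambda)\otimes V(-\Lambda')$ with $\Lambda,\Lambda'$ dominant, so $u=0$.
The last assertion holds because a word of length one has $J=\emptyset$, so that its basis elements are monomials.
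\end{proof}

The first two statements below say that $\cB(\hG)$ is perfect in the sense of \cite{BK07}, with the natural normalization by divided powers.

\begin{theorem}\label{thm:perfect}
Let $\kappa$ be a letter.
\begin{enumerate}
\item For $f\in\kk[\hG]$, we have $e_\kappa^df=0$ if and only if $e_\kappa^d\Phi=0$ for every $\Phi$ occurring in $f$.
\item For each $d\geq 0$, the operator $e_\kappa^{(d)}$ maps $\{\Phi\in\cB(\hG):e_\kappa^d\Phi\ne0,\ e_\kappa^{d+1}\Phi=0\}$ injectively into $\cB(\hG)$.
\item The same holds for the operators $f\mapsto fe_\kappa$.
\item For every $\lambda\in\hP$, the vectors $b_\Phi v_\lambda$ with $\Phi$ extremal of right weight $\lambda$ form a basis of $V(\lambda)$. All other $b_\Phi$ annihilate $v_\lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (1)--(3) follow from \eqref{eq:append} and Lemma~\ref{lem:ends}(2), applied to all words.
For example, in (2) the pullback $(e_\kappa^{(d)}\Phi)_\bk$ is either zero or the leading coefficient of $\Phi_{\bk\kappa}$.
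In the latter case it lies in $\cB_\bk$ and determines $\Phi_{\bk\kappa}$, hence $\Phi$.

For (4) we first show that if a matrix coefficient $f=\sum c_\Phi\Phi$ is extremal for right translation, then so is every $\Phi$ occurring in it.
These $\Phi$ have the same right weight $\lambda$ as $f$.
Let $\kappa$ be a letter of color $i$ with $d=\langle\lambda,\alpha_\kappa^\vee\rangle\ge0$.
Then $e_\kappa f=0$, so $e_\kappa\Phi=0$ by (1).
By \eqref{eq:sl2} and (2), the functions $\ol{s_i}\Phi$ are, up to sign, distinct elements of $\cB(\hG)$.
They are therefore the elements occurring in the extremal function $\ol{s_i}f$.
Repeating the argument proves the claim.

Now let $u=\sum\Phi(u)b_\Phi\in\dU1_\lambda$.
If $u\in\mathfrak a_\lambda$ and $\Phi$ is extremal of right weight $\lambda$, then $\Phi(u)=(u\Phi)(1)=0$.
Conversely, suppose $\Phi(u)=0$ for all such $\Phi$.
By the claim, $\xi(uv)=0$ for every extremal vector $v$ of weight $\lambda$ and every $\xi$, so $u\in\mathfrak a_\lambda$.
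Thus $\mathfrak a_\lambda$ is spanned by the $b_\Phi\in\dU1_\lambda$ with $\Phi$ not extremal.
\end{proof}

\subsection{Positivity of the theta basis}

In this subsection $\cB$ is the theta basis.
We use three further facts from \cite{GHKK18}.
The $\vartheta_{m,Q}$ have nonnegative integer coefficients (Theorem 1.13).
They are related by wall-crossing as $Q$ varies (Theorem 3.5).
A product of theta functions is a nonnegative integer combination of theta functions (Proposition 6.4).
The next argument is adapted from the proof of that proposition.

\begin{lemma}\label{lem:freeze positive}
Let $\Sigma_0$ be obtained from $\Sigma$ by freezing the indices outside $J_0\subset J$, and assume both seeds have reddening sequences.
Then every theta function of $\Sigma$ is a nonnegative integer combination of theta functions of $\Sigma_0$.
\end{lemma}
\begin{proof}
We may work with principal coefficients.
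Since $\cU(\Sigma)\subset\cU(\Sigma_0)$, there is a finite expansion $\vartheta_m=\sum c_q\vartheta^0_q$, in which all $q\ge m$ by \eqref{eq:pointed}.
Fix one of these labels $p$.
We truncate at an order in the $\hat y_k$ greater than that of $X^{p-m}$, so that only finitely many walls matter.
Each of them lies in a hyperplane $\sum a_k\nu_k=0$ with $a_k\ge0$, and those with $a$ supported on $J_0$ form the diagram of $\Sigma_0$.

Choose a general point $Q$ with $\nu_k(Q)$ very close to $\nu_k(p)$ for $k\in J_0$, and very large for $k\notin J_0$.
It can be reached from the positive chamber by a path crossing only walls of $\Sigma_0$.
Hence $\vartheta_{m,Q}=\sum c_q\vartheta^0_{q,Q}$ to the given order.
The ray $Q+\mathbb R_{\ge0}\,p$ meets no wall of $\Sigma_0$, so a broken line of $\Sigma_0$ ending at $Q$ with final exponent $p$ does not bend.
The coefficient of $X^p$ in $\vartheta^0_{q,Q}$ is thus $\delta_{pq}$.
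So $c_p$ is the coefficient of $X^p$ in $\vartheta_{m,Q}$.
\end{proof}

\begin{theorem}\label{thm:positive}
For $\Phi',\Phi''\in\cB(\hG)$, the expansions of $\Phi'\Phi''$ in $\cB(\hG)$ and of $b_{\Phi'}b_{\Phi''}$ in $\dot\cB$ have nonnegative integer coefficients.
In particular, all $e_\kappa^{(d)}$ act on the basis of each $V(\lambda)$ by matrices with nonnegative integer entries.
\end{theorem}
\begin{proof}
The coefficient of $\Phi$ in $\Phi'\Phi''$ can be computed on any word with $\Phi_\bk\ne0$.
There it is zero or a structure constant of theta functions.

The coefficient of $b_\Phi$ in $b_{\Phi'}b_{\Phi''}$ is $\Phi(b_{\Phi'}b_{\Phi''})$.
Choose a word $\bk'$ such that $b_{\Phi'}=\sum a_mE^m$ with $m\in M^+_{\bk'}$.
Let $\ell'$ be the linear form $X^m\mapsto a_m$ on $\kk[M_{\bk'}]$, so that $\ell'(\Psi_{\bk'})=\Psi(b_{\Phi'})$ for $\Psi\in\cB(\hG)$.
By Theorem~\ref{thm:gluing}, $\ell'$ takes only the values $0$ and $1$ on $\cB_{\bk'}$.
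Define $\bk''$ and $\ell''$ in the same way.
The lattice $M_{\bk'\bk''}$ is the sublattice of $M_{\bk'}\oplus M_{\bk''}$ on which the two weights at the junction agree, and
\[
\Phi(b_{\Phi'}b_{\Phi''})=(\ell'\otimes\ell'')(\Phi_{\bk'\bk''}).
\]

Freeze those indices $k$ of $\Sigma_{\bk'\bk''}$ for which $k$ lies in $\bk'$ and $k^+$ in $\bk''$.
The remaining matrix is $B_{\bk'}\oplus B_{\bk''}$.
Its scattering diagram is the union of two commuting diagrams, so its theta functions are products $L'\otimes L''$ of theta functions of $\Sigma_{\bk'}$ and $\Sigma_{\bk''}$.
By Lemma~\ref{lem:freeze positive}, $\Phi_{\bk'\bk''}$ is a nonnegative integer combination of such products.
There is no cancellation in this sum, so each product in it is polynomial in the $t_l$.
That is, $L'\in\cB_{\bk'}$ and $L''\in\cB_{\bk''}$.
Applying $\ell'\otimes\ell''$ gives a nonnegative integer.
\end{proof}

Together with Proposition~\ref{prop:three}, Theorems~\ref{thm:gluing}, \ref{thm:dual}, \ref{thm:perfect} and~\ref{thm:positive} prove Theorem~\ref{thm:main}.

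\section{Canonical basis elements as minors}

We return to an arbitrary coherent system $\cB$.
The basis attached to the empty word consists of the characters of $\hH$.
By Theorem~\ref{thm:gluing} there is thus, for each $\lambda\in\hP$, a unique $\Delta^\cB_\lambda\in\cB(\hG)$ whose restriction to $\hH$ is $h^\lambda$.
It has left and right weight $\lambda$, and is dual to $1_\lambda$.
We show that it is a minor, and then compute it on Coxeter double Bruhat cells.

\subsection{The canonical minor of a weight}

\begin{theorem}\label{thm:minor}
For all $\lambda\in\hP$ and $i\in I$ we have $\Delta^\cB_{s_i\lambda}(g)=\Delta^\cB_\lambda(\ol{s_i}^{\,-1}g\,\ol{s_i})$.
The function $\Delta^\cB_\lambda$ is a principal generalized minor of weight $\lambda$.
\end{theorem}
\begin{proof}
Write $\lambda=\Lambda-\Lambda'$ with $\Lambda$ and $\Lambda'$ dominant, in such a way that each $\alpha_j^\vee$ vanishes on at least one of them.
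The product $\psi=\Delta_\Lambda\Delta_{-\Lambda'}$ restricts to $h^\lambda$ on $\hH$, so $\Delta^\cB_\lambda$ occurs in it.
Let $\kappa$ be a letter of color $i$ with $d=\langle\lambda,\alpha_\kappa^\vee\rangle\ge0$.
Then $e_\kappa$ kills $v_\Lambda$ and $v_{-\Lambda'}$, while $\xi_\Lambda$ and $\xi_{-\Lambda'}$ vanish on the image of $e_{\ol\kappa}$.
So $e_\kappa\psi=\psi e_{\ol\kappa}=0$, and Theorem~\ref{thm:perfect} gives
\begin{equation}\label{eq:killed}
e_\kappa\Delta^\cB_\lambda=0,\qquad\Delta^\cB_\lambda e_{\ol\kappa}=0 .
\end{equation}

Now apply \eqref{eq:sl2} on both sides.
By Theorem~\ref{thm:perfect}(2) and (3), the function $\Phi=e_{\ol\kappa}^{(d)}\Delta^\cB_\lambda e_\kappa^{(d)}$ lies in $\cB(\hG)$.
It has left and right weight $s_i\lambda$, and
\[
\Phi(1_{s_i\lambda})=\Delta^\cB_\lambda\big(e_\kappa^{(d)}e_{\ol\kappa}^{(d)}1_\lambda\big)=\Delta^\cB_\lambda(1_\lambda)=1 .
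\]
Hence $\Phi=\Delta^\cB_{s_i\lambda}$.
By \eqref{eq:sl2} we also have $\Phi(g)=\pm\Delta^\cB_\lambda(\ol{s_i}^{\,-1}g\,\ol{s_i})$, and taking $g=1$ shows that the sign is positive.

Let $V$ be the representation spanned by the right translates of $v=\Delta_\lambda^\cB$.
Let $\dot w=\ol{s_{i_1}}\cdots\ol{s_{i_r}}$, with image $w$ in the Weyl group.
By what we have just proved, $(\dot wv)(g)=\Delta^\cB_{w\lambda}(\dot wg)$.
Left translations commute with the operators $f\mapsto e_\kappa f$.
So \eqref{eq:killed}, applied to $w\lambda$, shows that $\dot wv$ is killed by $e_i$ or $e_\bi$ for each $i$.
Thus $v$ is extremal.
Every element of $V$ has left weight $\lambda$, so the linear form $\xi(f)=f(1)$ vanishes on the weight spaces other than $V_\lambda$.
Finally $\xi(v)=1$ and $\xi(gv)=\Delta^\cB_\lambda(g)$.
\end{proof}

If $\lambda$ lies in the Tits cone or its negative, then $V$ is an irreducible highest- or lowest-weight representation, and $\Delta^\cB_\lambda$ is the classical minor.
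For all other $\lambda$ the representation $V$ is neither highest- nor lowest-weight.

\subsection{Restriction to Coxeter double Bruhat cells}

After relabeling we may take $c=s_1\cdots s_n$.
The associated exchange matrix $B$ has $b_{ij}=-a_{ij}$ for $i<j$ and $b_{ij}=a_{ij}$ for $i>j$.
The ring $\kk[G^{c,c^{-1}}]$ is the cluster algebra of $B$ with doubled principal coefficients.
It has initial cluster variables $x_j$ and invertible frozen variables $z_j$, $z_\bj$, and $\hat y_j=z_jz_\bj\prod_ix_i^{b_{ij}}$.
By the basis element with $\bfg$-vector $\lambda$ we mean $x^\bfg F^B_\bfg(\hat y)$, where $g_i=\langle\lambda,\alpha_i^\vee\rangle$.
The basis consists of these elements multiplied by Laurent monomials in the frozen variables.

\begin{proof}[Proof of Theorem~\ref{thm:intro minors}]
A generic point of the cell is
\[
x_{\ol1}(t_{\ol1})\cdots x_{\ol n}(t_{\ol n})\,h\,x_n(t_n)\cdots x_1(t_1),\qquad h\in\hH\cap G .
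\]
At this point the variables take the values $x_j=h^{\omega_j}$ and $z_j=t_jh^{\omega_j}\prod_{i<j}h^{a_{ij}\omega_i}$, and likewise for $z_\bj$ \cite[Section 3.2]{RSW16}.
It follows that $x^\bfg=h^\lambda$ and $\hat y_j=t_jt_\bj h^{\alpha_j}$.

Consider the word $\bk=(\ol1,\dots,\ol n,n,\dots,1)$.
By \eqref{eq:B} we have $B_\bk=B$.
All its indices are middle indices, so its monomials $\hat y_j$ are the ones just computed.
Let $m=(0,\dots,0;\lambda,\dots,\lambda)$.
Then $\nu(m)=\bfg$ by \eqref{eq:nu sorted}, so
\[
L_m=h^\lambda F^B_\bfg(\hat y).
\]
This is polynomial in the $t_j$ and $t_\bj$, and its restriction to the empty word is $h^\lambda$.
Its extension to $\hG$ given by Theorem~\ref{thm:gluing} is therefore $\Delta_\lambda^\cB$, which is a minor by Theorem~\ref{thm:minor}.
Proposition~\ref{prop:three} completes the proof.
\end{proof}

For the generic basis this has a concrete meaning.
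Let $K$ be a generic representation, of any dimension vector, of an acyclic quiver, and let $\lambda$ be its $\bfg$-vector.
Then the Euler characteristic of the quiver Grassmannian $\mathrm{Gr}_aK$ is the coefficient of $1_\lambda$ in the expansion of
\[
e_{\ol1}^{(a_1)}\cdots e_{\ol n}^{(a_n)}e_n^{(a_n)}\cdots e_1^{(a_1)}1_\lambda
\]
in the basis $\dot\cB$, and this basis does not depend on the orientation of the quiver.

\begin{example}
For the $r$-Kronecker quiver let $\lambda=(r-1)\omega_2-\omega_1$.
By the last theorem of \cite{RSW16}, a minor of weight $\lambda$ restricts to $h^\lambda(1+\hat y_1+\hat y_1\hat y_2)$.
Its square is a minor of weight $2\lambda$, in which $h^{2\lambda}\hat y_1\hat y_2$ has coefficient $2$.
For $r=2$ the corresponding coefficient of $\Delta^\cB_{2\lambda}$ is $0$, $1$ or $2$ for the theta, triangular or generic basis respectively.
So the three bases of $\kk[\hG]$ are distinct.
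For $r\ge3$ a generic representation of dimension $(2,2)$ has no subrepresentation of dimension $(1,1)$.
The generic minor of weight $2\lambda$ is then no longer the square of a minor of weight $\lambda$.
\end{example}

\end{document}
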